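\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator*{\Ex}{\mathbb{E}}
\DeclareMathOperator*{\Pro}{\mathbb{P}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\supp}{supp}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
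\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bA}{\mathbf{A}}

\title[Cocycle stability of $k$-wise independent complexes]{Cocycle stability in permutations of $k$-wise independent random complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chapman and Peled proved that the fundamental group of a Linial--Meshulam complex of density $p=n^{-1+\eta}$, $0<\eta<\frac12$, is a non-sofic hyperbolic group, provided that the complex has a good enough linear cocycle stability rate in permutations.

We prove such stability unconditionally, with a constant rate and throughout this range, for a \emph{$k$-wise independent} version of the model. For every $k$ we construct a random complex in which any $k$ triangles have exactly the Linial--Meshulam distribution, and which is a coboundary expander over all the symmetric groups at once. Its fundamental group is an infinite hyperbolic Kazhdan group without non-trivial sofic quotients. The case of full independence remains open.
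\end{abstract}

\maketitle

\section{\textbf{Introduction}}

The random complex $Y(n,p)$ of Linial and Meshulam \cite{LM} is obtained from the complete graph on $[n]$ by filling each triangle with probability $p$, independently of the others. Its first homology with $\FF_2$-coefficients disappears at $p=\frac{2\log n}{n}$. Its fundamental group survives much longer. Babson, Hoffman and Kahle \cite{BHK} showed that throughout the \emph{mid-range}
\[
p=n^{-1+\eta},\qquad 0<\eta<\tfrac12,
\]
this group is asymptotically almost surely (a.a.s.) non-trivial and hyperbolic. By Hoffman, Kahle and Paquette \cite{HKP}, it also has property (T) there.

Chapman and Lubotzky \cite{CL1,CL2} attached to a $2$-complex $\cY$ the \emph{cocycle Cheeger constant} $h_1(\cY,\Sym)$ and the smaller \emph{coboundary Cheeger constant} $h_1^B(\cY,\Sym)$. These measure how well the triangles test whether an assignment of permutations to the edges is a cocycle, respectively a coboundary, uniformly in the degree of the permutations. Chapman and Peled \cite{CP} bounded $h_1(\cY,\Sym)$ from below on both sides of the mid-range. Inside it, they showed that the hypothesis
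\begin{equation}\label{eq:CP}
h_1(\cY,\Sym)=\omega(n^{-3}p^{-1})\quad\text{a.a.s.\ for }\cY\sim Y(n,p)
\end{equation}
would make $\pi_1(\cY)$ a non-sofic hyperbolic group.

Such groups have since been found by other means. OpenAI \cite{OAI} constructed a hyperbolic group that is not residually finite, and Sandhu and Thom \cite{ST} built on this to obtain a non-sofic one. Lee and Miasnikov \cite{LeeM1,LeeM2} obtained non-sofic hyperbolic groups, including ones with property (T), from a model of random labeled graphs with prescribed local structure. These works do not address stability rates, and their complexes have a prescribed algebraic structure which is absent from $Y(n,p)$. As far as we know, no form of \eqref{eq:CP} has been established anywhere in the mid-range.

We establish it for complexes that no statistic of bounded degree can tell apart from $Y(n,p)$.

\begin{defn}
A random $2$-complex on $[n]$ with a complete $1$-skeleton is a \emph{$k$-wise $Y(n,p)$} if each triangle appears with probability $p$, and the appearances of any $k$ triangles are mutually independent.
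\end{defn}

\begin{thm}\label{thm:main}
Let $0<\eta<\frac12$, $p=n^{-1+\eta}$ and $k\in\mathbb N$. There is $c=c(\eta,k)>0$ and, for every large $n$, a $k$-wise $Y(n,p)$ complex $\cY$ such that a.a.s.:
\begin{enumerate}
\item $h_1(\cY,\Sym)\ge h_1^B(\cY,\Sym)\ge c$;
\item $\pi_1(\cY)$ is an infinite hyperbolic group with property \textup{(T)};
\item every homomorphism from $\pi_1(\cY)$ to a sofic group is trivial.
\end{enumerate}
\end{thm}

The rate in (1) is larger than the one in \eqref{eq:CP} by a factor of order $n^{2+\eta}$. It has the same order as the rate proved in \cite{CP} for the simply connected regime. At the cost of a smaller rate, all but a vanishing fraction of the triangles can be taken from the Linial--Meshulam model itself.

\begin{thm}\label{thm:general}
For every $\eps>0$ and $k\in\mathbb N$ there is $c>0$ with the following property. Let $n^{-1+\eps}\le p'\le p\le n^{-1/2-\eps}$, and define $p_0$ by $1-p=(1-p_0)(1-p')$. For large $n$ there is a $k$-wise $Y(n,p')$ complex $\cW$ such that, if $\cY_0\sim Y(n,p_0)$ is independent of $\cW$, then $\cY=\cY_0\cup\cW$ is a $k$-wise $Y(n,p)$ and a.a.s.
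\[
h_1^B(\cY,\Sym)\ge c\cdot\frac{p'}{p}.
\]
Moreover, a.a.s.\ $\pi_1(\cY)$ is infinite and hyperbolic, and has no non-trivial homomorphism to a sofic group.
\end{thm}

Taking $p'=n^{-1+\eps}$ with $\eps<\eta$, we see that adding $O(n^{2+\eps})$ triangles to the $\Theta(n^{2+\eta})$ triangles of a mid-range Linial--Meshulam complex makes the bound in \eqref{eq:CP} true, and keeps the fundamental group infinite and hyperbolic.

\begin{rem}
We do not prove \eqref{eq:CP} for fully independent triangles, and we do not know whether $\pi_1(Y(n,p))$ is residually finite in the mid-range. Our distribution is built for the purpose, and the constant we obtain tends to $0$ as $k$ grows. Theorem \ref{thm:main} does show that \eqref{eq:CP} cannot be refuted, and that soficity cannot be proved, by any argument which uses only the joint laws of boundedly many triangles. The proof of hyperbolicity in \cite{BHK} is an argument of this kind.
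\end{rem}

\begin{rem}
One cannot obtain Theorem \ref{thm:main} by planting a single known non-sofic complex. By the first moment method and the classification of sparse complexes in \cite{BHK}, a.a.s.\ every connected subcomplex with at most $k$ triangles of a mid-range $k$-wise $Y(n,p)$ has a virtually free fundamental group. The obstruction to soficity therefore has to be invisible at scale $k$. Our proof does not rely on the earlier non-sofic examples, though it borrows ideas from them.
\end{rem}

\subsection*{Proof ideas}

\subsubsection*{On forcing a triangle}
We first construct a finite complex $\cB$ with a distinguished triangle $\Delta_0$. Any $f\le k$ of its triangles span at least $f+2$ vertices, as in a strip of triangles. Nevertheless, for every assignment of permutations, the defect of $\Delta_0$ is at most $16$ times the total defect of the other triangles.

The complex is a union of cones over graphs of large girth. In a finite cover, each cone with one triangle removed yields a vector in an $\FF_2$-space of small dimension. If many of the removed triangles had large defect, there would be too many independent vectors.

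The idea of comparing ranks over a finite field, using polynomial sums along lines with marked incidences, is from \cite{OAI}. Its use for approximate actions, together with the graphs of Lazebnik and Ustimenko, is from \cite{ST}. Cancellation along coned-off graphs whose stars are lines is used in the counterexamples to Kaplansky's conjectures treated in \cite{LeeM1}. Our small dimension estimate is that of Guo, Kopparty and Sudan \cite{GKS} for lifted codes, with curves in place of lines (cf.\ \cite{LN}). We place the cones by random polynomial maps, in the spirit of Bukh \cite{Bukh}.

\subsubsection*{On the Cheeger constant}
There is a family of $n^{2+\eps}$ triangles which tests coboundaries as well as the complete complex does, up to a constant. We do not put these triangles in $\cY$. Instead we force each of them many times, by planting random copies of $\cB\setminus\Delta_0$.

\subsubsection*{On exact independence}
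The planted triangles are positively correlated. We cancel these correlations by an independent background, which is formally a Poisson process of clusters with \emph{negative} intensities. Because $\cB$ is locally sparse, this signed measure is positive on a large set of configurations, and restricting to that set gives the right marginals up to a superpolynomially small error. Signed expansions were used to realize prescribed correlations in \cite{KLS}, and our positivity argument resembles the proof of the local lemma (cf.\ \cite{SS}). The remaining error is removed as in Alon, Goldreich and Mansour \cite{AGM}. That $k$-wise independent graphs can contain unexpected subgraphs was shown by Alon and Nussboim \cite{AN}. Here we need a positive fraction of all the triangles to be planted.

\subsection*{Outline}
Section \ref{sec:prelims} contains the definitions and the sparse test for coboundaries. Section \ref{sec:structure} collects properties shared by all $k$-wise independent complexes. In Section \ref{sec:gadget} we construct $\cB$, and in Section \ref{sec:hiding} we show how to hide planted clusters. The theorems are proved in Section \ref{sec:proof}.

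\section{\textbf{Cochains with permutation coefficients}}\label{sec:prelims}

\subsection{Cheeger constants}
For $\sigma\in\Sym(N)$, let $\|\sigma\|$ be the fraction of points moved by $\sigma$. Then $d(\sigma,\tau)=\|\sigma\tau^{-1}\|$ is a bi-invariant metric. A \emph{cochain} $\alpha$ of a $2$-dimensional simplicial complex $\cY$ assigns to every oriented edge $xy$ an element $\alpha(xy)=\alpha(yx)^{-1}$ of $\Sym(N)$, for some $N$. We also put $\alpha(xx)=\Id$. Write
\[
T_\alpha(x,y,z)=\|\alpha(xy)\alpha(yz)\alpha(zx)\|.
\]
This quantity is symmetric in $x,y,z$, and vanishes when two of them coincide. For a set $S$ of triangles, let $\df_\alpha(S)=\sum_{\Delta\in S}T_\alpha(\Delta)$.

As in \cite{CP}, triangles are weighted uniformly, and the probability measure $\mu_1$ on edges is proportional to the number of triangles containing an edge. Thus
\[
\|\delta\alpha\|=\frac{\df_\alpha(\cY(2))}{|\cY(2)|},\qquad d(\alpha,\alpha')=\Ex_{e\sim\mu_1}[d(\alpha(e),\alpha'(e))].
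\]
The \emph{cocycles} are the cochains with $\|\delta\alpha\|=0$. Among them are the \emph{coboundaries} $\delta\beta(xy)=\beta(x)^{-1}\beta(y)$, where $\beta\colon\cY(0)\to\Sym(N)$. We let $h_1^B(\cY,\Sym)$ be the supremum of all $h$ such that
\[
\|\delta\alpha\|\ge h\cdot\min_\beta d(\alpha,\delta\beta)
\]
for every $N$ and every $\Sym(N)$-valued cochain $\alpha$. The constant $h_1(\cY,\Sym)$ is defined by minimizing over cocycles instead, so $h_1\ge h_1^B$. In \cite{CP} the minimum also ranges over permutations of other degrees. This can only increase both constants, so our lower bounds apply to their definitions as well.

Given cochains $\alpha,\alpha'$ with values in $\Sym(N)$ and $\Sym(N')$, their product $\alpha\times\alpha'$ acts coordinatewise on $[N]\times[N']$. It satisfies
\begin{equation}\label{eq:product}
1-T_{\alpha\times\alpha'}=(1-T_\alpha)(1-T_{\alpha'}),\qquad\text{so}\qquad \max(T_\alpha,T_{\alpha'})\le T_{\alpha\times\alpha'}\le T_\alpha+T_{\alpha'}.
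\end{equation}

\subsection{Sofic quotients}
A group $H$ is \emph{sofic} if for every finite $F\subseteq H$ and $\rho>0$ there is a map $f\colon F\to\Sym(N)$, for some $N$, such that $d(f(g)f(h),f(gh))<\rho$ whenever $g,h,gh\in F$, and $\|f(g)\|\ge\frac12$ for all $1\ne g\in F$. Finite groups are sofic.

\begin{lem}\label{lem:sofic}
Let $\cY$ be a complex on $[n]$ with a complete $1$-skeleton, in which every edge lies in a triangle. If $h_1^B(\cY,\Sym)>0$, then every homomorphism from $\pi_1(\cY)$ to a sofic group is trivial.
\end{lem}

\begin{proof}
Let $g_{xy}$ be the image of the loop $1\to x\to y\to1$ under such a homomorphism. These elements generate the image, $g_{1x}=1$, and $g_{xy}g_{yz}=g_{xz}$ for every triangle $xyz$ of $\cY$. Take $f$ as above with $F=\{g_{xy}\}$, and put $\alpha(xy)=f(g_{xy})$ for $x<y$. Then $\|\delta\alpha\|<\rho$. As $\rho\to0$, the distance from $\alpha$ to the coboundaries tends to $0$. Since $\mu_1$ has full support, $T_\alpha(1,x,y)\to0$ for all $x<y$. On the other hand $\|f(1)\|<\rho$, so $g_{xy}\neq1$ would give $T_\alpha(1,x,y)\ge\frac12-2\rho$.
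\end{proof}

\subsection{A sparse test for coboundaries}
In this subsection we identify $[n]$ with $\ZZ_n$, and $\alpha$ is a cochain on the complete graph.

\begin{lem}\label{lem:test}
For every $r\ge1$ and $n\ge2$ there is a probability measure $\xi$ on $\ZZ_n^3$ such that:
\begin{enumerate}
\item any two of the three coordinates are uniformly distributed on $\ZZ_n^2$;
\item every point in the support of $\xi$ has mass at least $n^{-2-2/r}/(8r^2)$;
\item for every $\alpha$ there is $\beta$ with $\displaystyle\Ex_{x,y\in\ZZ_n}[d(\alpha(xy),\delta\beta(xy))]\le17r^2\cdot\Ex_{\xi}[T_\alpha]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s=\lceil n^{1/r}\rceil$. Let $u,v$ be independent and uniform in $\{0,\dots,n-1\}$. Expand them in base $s$ as $u=u_1+\dots+u_r$ and $v=v_1+\dots+v_r$, where $u_i,v_i\in s^{i-1}\cdot\{0,\dots,s-1\}$. Let $\zeta_0$ be the law of $au_i+a'v_j\in\ZZ_n$, where $i,j\in[r]$ and $a,a'\in\{0,1\}$ are uniform and independent. Let $\zeta$ be the average of $\zeta_0$ and the uniform measure on its support. Define $\xi$ as the law of $(x,y,x+y-t)$, where $x,y$ are uniform and $t\sim\zeta$, all independent. Clause (1) is clear. Clause (2) holds since $|\supp\zeta_0|\le(rs)^2$ and $s\le2n^{1/r}$.

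For (3), put
\[
Q(x,x';y,y')=\|\alpha(xy)\alpha(yx')\alpha(x'y')\alpha(y'x)\|=d\big(\alpha(xy)\alpha(yx'),\,\alpha(xy')\alpha(y'x')\big).
\]
This is a pseudo-metric in $(y,y')$ and, by symmetry, in $(x,x')$. By bi-invariance, for any vertex $o$,
\begin{equation}\label{eq:square}
Q(x,x';y,y')\le T_\alpha(x,y,o)+T_\alpha(x',y,o)+T_\alpha(x',y',o)+T_\alpha(x,y',o).
\end{equation}
Let $x,y$ be uniform, and let $x_i=x+u_1+\dots+u_i$ and $y_j=y+v_1+\dots+v_j$. Then
\[
Q(x,x+u;y,y+v)\le\sum_{i,j\in[r]}Q(x_{i-1},x_i;y_{j-1},y_j).
\]
Apply \eqref{eq:square} to each term with $o=x_{i-1}+y_{j-1}$. The resulting triples are $(x_{i-1}+au_i,\,y_{j-1}+a'v_j,\,o)$. Their first two coordinates are uniform and independent of $(u,v)$, and the sum of these two coordinates minus the third is $au_i+a'v_j$. Since $\zeta_0\le2\zeta$, the average $\bar Q$ of $Q$ over $\ZZ_n^4$ satisfies $\bar Q\le8r^2\Ex_\xi[T_\alpha]$.

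Now let $(x,y,z)\sim\xi$, and let $z',w$ be uniform and independent of them and of each other. Then
\[
T_\alpha(x,y,z')\le T_\alpha(x,y,z)+Q(z,z';x,y)\le T_\alpha(x,y,z)+Q(z,z';x,w)+Q(z,z';w,y).
\]
By (1), the triple on the left and both quadruples on the right are uniform. So the average of $T_\alpha$ over $\ZZ_n^3$ is at most $\Ex_\xi[T_\alpha]+2\bar Q\le17r^2\Ex_\xi[T_\alpha]$. Choose a vertex $z'$ which does at least as well as the average, and let $\beta(x)=\alpha(z'x)$. Then $d(\alpha(xy),\delta\beta(xy))=T_\alpha(x,y,z')$, and (3) follows.
\end{proof}

\section{\textbf{Structural properties of $k$-wise independent complexes}}\label{sec:structure}

The geometric input we need is deterministic. Its hypothesis is what \cite{BHK} call $(\gamma,m,3)$-sparseness, and it implies their $(\gamma,m)$-sparseness.

\begin{fact}[Lemma 3.12 in \cite{BHK}]\label{fact:BHK}
For every $\gamma>\frac12$ there is $m$ with the following property. Let $\cY$ be a complex on $[n]$ with a complete $1$-skeleton, in which any $f\le m$ triangles span at least $\gamma f$ vertices outside $\{1,2,3\}$. Then $\cY$ satisfies a linear isoperimetric inequality, so $\pi_1(\cY)$ is hyperbolic, and the loop $1\to2\to3\to1$ is not contractible.
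\end{fact}

\begin{lem}\label{lem:structure}
For every $\eps>0$ there is $k_0$ such that the following holds a.a.s.\ whenever $n^{-1+\eps}\le p\le n^{-1/2-\eps}$ and $\cY$ is a $k_0$-wise $Y(n,p)$.
\begin{enumerate}
\item $\pi_1(\cY)$ is non-trivial and hyperbolic.
\item Every edge lies in between $np/2$ and $2np$ triangles. In particular $|\cY(2)|\le pn^3$, and $\mu_1(e)\le4/\binom n2$ for every edge $e$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma=\frac12+\frac\eps2$ and let $m$ be as in Fact \ref{fact:BHK}. Choose an even $k_0\ge\max(m,6/\eps)$. For $f\le m$, the expected number of sets of $f$ triangles of $\cY$ which span fewer than $\gamma f$ vertices outside $\{1,2,3\}$ is $O(n^{\gamma f}p^f)=o(1)$. This gives (1).

The number of triangles containing a given edge has the same $k_0$-th central moment as ${\rm Bin}(n-2,p)$, which is $O((np)^{k_0/2})$. So it falls outside $[np/2,2np]$ with probability $O((np)^{-k_0/2})=O(n^{-3})$. A union bound gives (2).
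\end{proof}

\section{\textbf{A locally sparse complex with a forced triangle}}\label{sec:gadget}

\begin{prop}\label{prop:gadget}
For every $k\ge2$ there is a finite $2$-dimensional simplicial complex $\cB$ with more than $k$ triangles, and a triangle $\Delta_0\in\cB(2)$, such that:
\begin{enumerate}
\item for $1\le f\le k$, any $f$ triangles of $\cB$ span at least $f+2$ vertices;
\item every cochain $\alpha$ of $\cB$, of any degree, satisfies $T_\alpha(\Delta_0)\le16\cdot\df_\alpha(\cB(2)\setminus\{\Delta_0\})$.
\end{enumerate}
\end{prop}

\subsection{Two algebraic ingredients}

\begin{fact}[Lazebnik--Ustimenko \cite{LU}]\label{fact:LU}
For every odd $g\ge3$ and every prime power $q$ there is a $q$-regular bipartite graph $D(g,q)$ of girth at least $g+5$, both of whose sides are copies of $\FF_q^g$. The neighborhood of every vertex is an affine line.
\end{fact}

The last assertion can be read from the definition of $D(g,q)$. Two vertices $u,w$ are adjacent when $w_i-u_i=w_{a(i)}u_{b(i)}$ for $2\le i\le g$, for certain indices $a(i),b(i)<i$. So if one of them is fixed, every coordinate of the other is an affine function of its first coordinate.

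Let $q=2^s$. For a polynomial map $\gamma\colon\FF_q\to\FF_q^m$, consider the formal sum $\sum_{t\in\FF_q}[\gamma(t)]$ in the $\FF_2$-vector space with basis $\FF_q^m$. Let $\cC(m,d,q)$ be the span of these sums, over all $\gamma$ whose coordinates have degree at most $d$.

\begin{lem}\label{lem:lowrank}
For fixed $m,d\ge1$ we have $\dim\cC(m,d,q)=o(q^m)$ as $q=2^s\to\infty$.
\end{lem}

\begin{proof}
The dimension is unchanged by extending scalars to $\FF_q$. The monomials $x^a$, $a\in\{0,\dots,q-1\}^m$, are linearly independent functions on $\FF_q^m$. It suffices to show that all but $o(q^m)$ of them sum to zero along every $\gamma$.

Fix $h$ with $2^h\ge2dm$, and write each $a_i$ with $s$ binary digits. Call $a$ \emph{good} if there are $h$ consecutive positions in which all of $a_1,\dots,a_m$ have the digit $0$. The fraction of exponents which are not good is at most $(1-2^{-hm})^{\lfloor s/h\rfloor}=o(1)$.

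Since $x^q=x$ on $\FF_q$, squaring the function $x^a$ shifts the digits of every $a_i$ cyclically. So if $a$ is good, then $(x^a)^{2^j}=x^{a'}$ as functions, for some $j$ and some $a'$ with all $a'_i<q/2^h$. The polynomial $\gamma(t)^{a'}$ has degree less than $dmq/2^h\le q-1$, so its values on $\FF_q$ sum to $0$. Squaring is additive and injective, and hence $\sum_t\gamma(t)^a=0$ as well.
\end{proof}

\subsection{The construction}
Fix an odd $g\ge\max(k,3)$ and let $m=(g+1)k+1$. Let $q$ be a power of $2$, large in terms of $k$ and $g$. Put $M=q^m$ and $\cC=\cC(m,2k,q)$. By Lemma \ref{lem:lowrank} we may assume that
\begin{equation}\label{eq:dimC}
\dim\cC\le M/32.
\end{equation}
Let $\cG=D(g,q)$. It has $L=q^{g+1}$ edges, and $L^k=M/q$. Fix an edge $e_0$ of $\cG$.

Let $U$ and $W$ be disjoint copies of $\FF_q^m$. A \emph{placement} is a map $\phi\colon\cG(0)\to U\sqcup W$ which sends the first side of $\cG$ to $U$ and the second to $W$, and which is given on each side by polynomials of total degree at most $2k$. If $\phi$ is a uniformly random placement, then by interpolation its values at any $2k$ distinct vertices are independent, and each is uniform in $U$ or in $W$.

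Given a family $(\phi_j)_{j\in J}$ of injective placements, let $\cB$ be the complete bipartite graph on $U\sqcup W$, together with a new vertex $c_j$ for each $j\in J$, and the triangles
\[
\Delta_{j,e}=\{c_j\}\cup\phi_j(e),\qquad j\in J,\ e\in\cG(1),
\]
with their edges. We call the triangles $\Delta_{j,e_0}$ \emph{marked}, and denote the set of all other triangles by $R_0$.

\begin{claim}\label{clm:family}
There is a family of injective placements with $|J|\ge M^2/2$, such that the edges $\phi_j(e_0)$ are distinct and $\cB$ satisfies clause $(1)$ of Proposition \ref{prop:gadget}.
\end{claim}

\begin{proof}
Sample $M^2$ independent uniform placements. The expected number of distinct edges $\phi_j(e_0)$ is at least $(1-1/e)M^2$. The expected number of non-injective placements is at most $M^2\cdot2q^{2g}/M\le2M^2/q$.

Consider a set $F$ of $f$ pairs $(j,e)$, where $1\le f\le k$, in which $t$ different indices $j$ occur. Its \emph{slots} are the pairs $(j,a)$ such that $a\in e$ for some $(j,e)\in F$. The girth of $\cG$ exceeds $k$, so the edges paired with each index form a forest. Hence the number of slots is between $f+t$ and $2k$. Call $F$ \emph{dense} if $\phi_j(a)$ takes at most $f+1-t$ different values on the slots.

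Reveal these independent values one at a time. If $F$ is dense, then at least $(f+t)-(f+1-t)=2t-1$ of them repeat an earlier value. This has probability $O_k(M^{-(2t-1)})$. There are $O_k(M^{2t}L^k)$ sets $F$ with a given $t$, so the expected number of dense sets is $O_k(ML^k)=O_k(M^2/q)$.

Thus, for large $q$, there is an outcome in which the number of distinct edges $\phi_j(e_0)$ exceeds the total number of non-injective placements and dense sets by at least $M^2/2$. Keep one index for each such edge. Then discard the non-injective placements, and one index from each remaining dense set. Any $f\le k$ of the surviving triangles span $t$ apexes and at least $f+2-t$ vertices of $U\sqcup W$, for some $t$.
\end{proof}

\subsection{The rank inequality}
Fix a family as in Claim \ref{clm:family}.

\begin{claim}\label{clm:rank}
Every cochain $\alpha$ of $\cB$ satisfies
\[
\frac1{|J|}\sum_{j\in J}T_\alpha(\Delta_{j,e_0})\le\frac14+\frac2{|J|}\df_\alpha(R_0).
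\]
\end{claim}

\begin{proof}
Suppose $\alpha$ has values in $\Sym(N)$, and let $\Sym(N)$ act on the right by $i\cdot\sigma=\sigma^{-1}(i)$. Consider the $\FF_2$-vector space with basis $[x,y,i]$, where $x\in U$, $y\in W$ and $i\in[N]$. We think of $[x,y,i]$ as the edge from $(x,i)$ to $(y,i\cdot\alpha(xy))$ in the covering graph defined by $\alpha$.

The edges at a vertex $(x,i)$ are $\{[x,y,i]\}_{y\in W}$, and the edges at a vertex $(y,i)$ are $\{[x,y,i\cdot\alpha(yx)]\}_{x\in U}$. In both cases they are indexed by $\FF_q^m$, so their span contains a copy of $\cC$. Let $V$ be the sum of these $2MN$ copies. By \eqref{eq:dimC},
\[
\dim V\le M^2N/16\le|J|N/8.
\]

For $j\in J$, $i\in[N]$ and an edge $e$ of $\cG$ with $\phi_j(e)=xy$, where $x\in U$ and $y\in W$, put
\[
b_{j,e,i}=[x,\,y,\,i\cdot\alpha(c_jx)]+[x,\,y,\,i\cdot\alpha(c_jy)\alpha(yx)].
\]
This vector is zero exactly when $i$ is fixed by $\alpha(c_jx)\alpha(xy)\alpha(yc_j)$.

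Fix $j$ and $i$, and sum over $e$. Group the first terms according to the endpoint $u$ of $e$ on the first side of $\cG$. The terms belonging to $u$ are edges at the single vertex $(x,i\cdot\alpha(c_jx))$, where $x=\phi_j(u)$. They are indexed by the values of $\phi_j$ along the neighborhood of $u$. This neighborhood is a line, so the terms form a curve of degree at most $2k$, and their sum lies in $V$. In the same way, the second terms belonging to a vertex $w$ on the second side form such a curve at $(y,i\cdot\alpha(c_jy))$, where $y=\phi_j(w)$. Therefore $\sum_eb_{j,e,i}\in V$.

It follows that every $b_{j,e_0,i}$ lies in the span of $V$ and the vectors $b_{j,e,i}$ with $e\ne e_0$. Only $N\cdot\df_\alpha(R_0)$ of the latter are non-zero, as $j,e,i$ vary.

For a fixed $j$, the vectors $b_{j,e_0,i}$ are the vectors $[x,y,a]+[x,y,a\cdot\sigma]$, $a\in[N]$, where $xy=\phi_j(e_0)$ and $\|\sigma\|=T_\alpha(\Delta_{j,e_0})$. The dimension of their span is $N$ minus the number of cycles of $\sigma$, which is at least $N\|\sigma\|/2$. Different indices $j$ have different edges $\phi_j(e_0)$, so these spans are independent. We conclude that
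\[
\frac N2\sum_{j\in J}T_\alpha(\Delta_{j,e_0})\le\frac{|J|N}8+N\cdot\df_\alpha(R_0).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gadget}]
It remains to show that some marked triangle satisfies clause (2). Suppose not. Then for each $j\in J$ there is a cochain $\alpha_j$ with
\[
t_j:=T_{\alpha_j}(\Delta_{j,e_0})>16\cdot\df_{\alpha_j}(R_0).
\]
Let $r_j=\lceil1/t_j\rceil\le2/t_j$. Let $\alpha$ be the product, over all $j$, of $r_j$ copies of $\alpha_j$. By \eqref{eq:product},
\[
T_\alpha(\Delta_{j,e_0})\ge1-(1-t_j)^{r_j}>\tfrac12\ \text{ for all }j,\qquad\df_\alpha(R_0)\le\sum_{j\in J}\frac{r_jt_j}{16}\le\frac{|J|}8.
\]
This contradicts Claim \ref{clm:rank}.
\end{proof}

\section{\textbf{Hiding planted clusters}}\label{sec:hiding}

Let $\Omega$ be the set of all triangles on $[n]$, and fix integers $b\ge k\ge2$. A \emph{cluster} is a subset of $\Omega$ of size $b$. Suppose each cluster $C$ is sampled a Poisson number of times with mean $\lambda(C)$, independently of the others, and let $\cZ$ be the union of the sampled clusters. For $S\subseteq\Omega$, write
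\[
\lambda[S]=\sum_{C\supseteq S}\lambda(C).
\]

\begin{prop}\label{prop:hiding}
There is $\theta_0=\theta_0(b,k)\in(0,1)$ such that the following holds for every $\eps>0$ and all large $n$. Assume that $n^{-1}\le p\le n^{-1/2}$, and that
\begin{equation}\label{eq:hyp}
\lambda[S]\le\theta_0p\ \text{ if }|S|=1,\qquad\lambda[S]\le n^{-\eps}p^{|S|}\ \text{ if }2\le|S|\le k.
\end{equation}
Then $\cZ$ can be coupled with a $k$-wise $Y(n,p)$ complex $\cW$ so that $\Pro[\cZ\subseteq\cW(2)]\ge1-1/n$.
\end{prop}

In this section $S$ and $I$ denote non-empty subsets of $\Omega$ of size at most $k$. A quantity is \emph{negligible} if it is $O(n^{-a})$ for every $a$, with implied constants depending only on $a,b,k,\eps$.

\subsection{A signed intensity}
Let $c_1,\dots,c_k$ solve the triangular system $\sum_{s=t}^k\binom{b-t}{s-t}c_s=1$, $1\le t\le k$. Then $\sum_{S\supseteq I}c_{|S|}\lambda[S]=\lambda[I]$ for every $I$. By inclusion--exclusion,
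\[
\sum_{S\cap I\ne\emptyset}c_{|S|}\lambda[S]=\sum_{C\cap I\neq\emptyset}\lambda(C)=-\log\Pro[\cZ\cap I=\emptyset].
\]
Define
\[
\nu(S)=-c_{|S|}\lambda[S]-\mathbf 1_{|S|=1}\cdot\log(1-p),\qquad\nu_I=\sum_{S\cap I\ne\emptyset}\nu(S).
\]
Then
\begin{equation}\label{eq:target}
e^{-\nu_I}\cdot\Pro[\cZ\cap I=\emptyset]=(1-p)^{|I|}.
\end{equation}
Put $K=2^b\max_s|c_s|\ge1$ and $\theta_0=1/(4\cdot12^kK)$. For large $n$, every $\Delta\in\Omega$ and every $I$ satisfy
\begin{equation}\label{eq:nu}
\frac p2\le\nu(\{\Delta\})\le2p,\qquad\sum_{S\supseteq I,\ |S|\ge2}|\nu(S)|\le K\lambda[I].
\end{equation}

If $\nu$ were non-negative, a Poisson process with intensity $\nu$ would miss $I$ with probability $e^{-\nu_I}$, and by \eqref{eq:target} we would be done. We now build a substitute for this process.

\subsection{A positive measure}
A \emph{multiset} is a function $A\colon\Omega\to\ZZ_{\ge0}$. Its size is $|A|=\sum_\Delta A(\Delta)$, and we regard sets and single triangles as multisets. Take a variable $z_\Delta$ for each triangle, write $z^A=\prod_\Delta z_\Delta^{A(\Delta)}$, and define $w$ by the power series identity
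\[
\exp\Big(\sum_S\nu(S)z^S\Big)=\sum_Aw(A)z^A.
\]
Then $w(0)=1$. Applying $z_\Delta\,\partial/\partial z_\Delta$ gives
\begin{equation}\label{eq:recursion}
A(\Delta)\,w(A)=\sum_{\Delta\in S\subseteq\supp A}\nu(S)\,w(A-S).
\end{equation}
For $\Delta\in\Omega$ let
\[
X_\Delta(A)=\sum_{S\ni\Delta,\ |S|\ge2}|\nu(S)|\Big(\frac4p\Big)^{|S|}\prod_{\Delta'\in S\setminus\{\Delta\}}A(\Delta').
\]
Call $A$ \emph{tame} if $X_\Delta(A)\le1$ for every $\Delta\in\Omega$. The empty multiset is tame, and so is every sub-multiset of a tame one.

\begin{claim}\label{clm:positive}
If $A$ is tame, then $w(A)>0$, and for every $\Delta\in\supp A$,
\[
\frac p4\le\frac{A(\Delta)\,w(A)}{w(A-\Delta)}\le3p.
\]
\end{claim}

\begin{proof}
We use induction on $|A|$. Let $\Delta\in S\subseteq\supp A$. Removing the triangles of $S\setminus\{\Delta\}$ from $A-\Delta$ one by one, the induction hypothesis gives
\[
0<\frac{w(A-S)}{w(A-\Delta)}\le\prod_{\Delta'\in S\setminus\{\Delta\}}\frac{4A(\Delta')}p.
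\]
Divide \eqref{eq:recursion} by $w(A-\Delta)$. The term $S=\{\Delta\}$ contributes a number in $[p/2,2p]$. The other terms contribute at most $\frac p4X_\Delta(A)\le\frac p4$ in absolute value.
\end{proof}

In particular $w(A)\le\prod_\Delta(3p)^{A(\Delta)}/A(\Delta)!$ for tame $A$, so $w$ is summable over the tame multisets. Let $\bA$ be a random tame multiset with law proportional to $w$.

\begin{claim}\label{clm:tame}
Let $\ell=\lceil\log^2n\rceil$. For every multiset $A_1$ with $|A_1|\le k\ell$, the probability that $\bA+A_1$ is not tame is at most $n^32^{-\ell}$.
\end{claim}

\begin{proof}
Write $(x)_j=x(x-1)\cdots(x-j+1)$. If $A$ is tame and $A'\le A$, then iterating Claim \ref{clm:positive} gives
\[
w(A)\prod_\Delta(A(\Delta))_{A'(\Delta)}\le(3p)^{|A'|}\,w(A-A').
\]
Summing over $A$, we get $\Ex\prod_\Delta(\bA(\Delta))_{A'(\Delta)}\le(3p)^{|A'|}$. The right hand side is the corresponding factorial moment of a multiset $\Pi$ whose coordinates are independent Poisson variables of mean $3p$. Monomials are non-negative combinations of products of falling factorials. So every polynomial with non-negative coefficients has an expectation at $\bA$ no larger than at $\Pi$. By Markov's inequality and a union bound, it suffices to prove that
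\begin{equation}\label{eq:moment}
\Ex\big[X_\Delta(\Pi+A_1)^\ell\big]\le2^{-\ell}\qquad\text{for all }\Delta\in\Omega.
\end{equation}

First, let $A_2$ be any multiset with $|A_2|\le2k\ell$. Then
\[
\Ex[X_\Delta(\Pi+A_2)]=\sum_{S\ni\Delta,\ |S|\ge2}|\nu(S)|\Big(\frac4p\Big)^{|S|}\prod_{\Delta'\in S\setminus\{\Delta\}}(3p+A_2(\Delta')).
\]
Expand the product, and let $I\setminus\{\Delta\}$ be the set of triangles at which the term $A_2(\Delta')$ is chosen. By \eqref{eq:nu} and \eqref{eq:hyp}, for large $n$,
\begin{equation}\label{eq:mean}
\Ex[X_\Delta(\Pi+A_2)]\le12^kK\sum_{I\ni\Delta}\frac{\lambda[I]}{p^{|I|}}\prod_{\Delta'\in I\setminus\{\Delta\}}A_2(\Delta')\le12^kK\big(\theta_0+k(2k\ell)^kn^{-\eps}\big)\le\frac12.
\end{equation}

Next we pass to higher moments, by a standard argument (cf.\ \cite{JOR}). For a polynomial $G$ with non-negative coefficients, the Poisson identity $\Ex[\Pi(\Delta')G(\Pi)]=3p\Ex[G(\Pi+\Delta')]$ and the monotonicity of $G$ give
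\[
\Ex\big[(\Pi+A_2)(\Delta')\cdot G(\Pi)\big]\le(3p+A_2(\Delta'))\cdot\Ex[G(\Pi+\Delta')].
\]
Apply this successively to the distinct triangles $\Delta'\in S\setminus\{\Delta\}$, in each term of one factor of $X_\Delta(\Pi+A_2)^j$. We obtain
\[
\Ex\big[X_\Delta(\Pi+A_2)^j\big]\le\Ex[X_\Delta(\Pi+A_2)]\cdot\max_{|A_3|\le k}\Ex\big[X_\Delta(\Pi+A_2+A_3)^{j-1}\big].
\]
Starting from $A_2=A_1$ and $j=\ell$, all the multisets that arise have size at most $2k\ell$. So \eqref{eq:moment} follows from \eqref{eq:mean}.
\end{proof}

\begin{claim}\label{clm:void}
For every $I$, the difference $\Pro[\supp\bA\cap I=\emptyset]-e^{-\nu_I}$ is negligible.
\end{claim}

\begin{proof}
Write $\exp\big(\sum_{S\cap I\ne\emptyset}\nu(S)z^S\big)=\sum_{A_1}u(A_1)z^{A_1}$. By \eqref{eq:nu} and \eqref{eq:hyp}, $\sum_{S\cap I\ne\emptyset}|\nu(S)|\le3kp\le1$ for large $n$. Hence $|\nu_I|\le1$, and
\[
\sum_{A_1}u(A_1)=e^{\nu_I},\qquad\sum_{A_1}|u(A_1)|\le e,\qquad\sum_{|A_1|>k\ell}|u(A_1)|\le\sum_{j>\ell}\frac1{j!}.
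\]
The complementary factor $\exp\big(\sum_{S\cap I=\emptyset}\nu(S)z^S\big)$ is obtained from $\sum_Aw(A)z^A$ by setting $z_\Delta=0$ for $\Delta\in I$. Therefore
\[
w(A)=\sum_{\substack{A_0+A_1=A\\ \supp A_0\cap I=\emptyset}}w(A_0)\,u(A_1).
\]
Sum this over all tame $A$. Every $A_0$ that appears is tame, so the double sum converges absolutely. After normalizing,
\[
1=\sum_{A_1}u(A_1)\cdot\Pro[\,\supp\bA\cap I=\emptyset\ \text{ and }\ \bA+A_1\text{ is tame}\,].
\]
By Claim \ref{clm:tame} and the bounds on $u$, the right hand side differs from $e^{\nu_I}\Pro[\supp\bA\cap I=\emptyset]$ by a negligible amount.
\end{proof}

\subsection{Removing the error}

\begin{proof}[Proof of Proposition \ref{prop:hiding}]
Take $\bA$ independent of $\cZ$, and let $\cW_0=\cZ\cup\supp\bA$. By Claim \ref{clm:void} and \eqref{eq:target}, the difference $\Pro[\cW_0\cap I=\emptyset]-(1-p)^{|I|}$ is negligible for every $I$. For a set of triangles $E$, put
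\[
\chi_I(E)=\prod_{\Delta\in I}\frac{\mathbf 1_{\Delta\in E}-p}{\sqrt{p(1-p)}}.
\]
Under the law of $Y(n,p)$, these functions are orthonormal and have mean zero. We have $|\chi_I|\le n^k$. Also, $\chi_I$ is a linear combination of a constant and the indicators of $E\cap S=\emptyset$, $S\subseteq I$, with coefficients $O(n^k)$. Hence $a_I=\Ex[\chi_I(\cW_0)]$ is negligible.

There are $O(n^{3k})$ sets $I$, so for large $n$ the function $1-(n-1)\sum_Ia_I\chi_I$ is non-negative. It is thus the density, with respect to $Y(n,p)$, of a random set $\cW_1$, and $\Ex[\chi_I(\cW_1)]=-(n-1)a_I$. Toss an independent coin, and let the triangle set of $\cW$ be $\cW_0$ with probability $1-1/n$ and $\cW_1$ with probability $1/n$. Then $\Ex[\chi_I(\cW(2))]=0$ for every $I$. The constant function and the $\chi_S$, $S\subseteq I$, span all functions of $E\cap I$. So $\cW$ is a $k$-wise $Y(n,p)$.
\end{proof}

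\section{\textbf{The mid-range: coboundary expansion}}\label{sec:proof}

\subsection{The planted triangles}
Let $\eps,k,p',p$ be as in Theorem \ref{thm:general}. Increasing $k$ only strengthens the theorem, so we assume that $k\ge\max(2,k_0)$, with $k_0$ from Lemma \ref{lem:structure}. Let $\cB$ and $\Delta_0=\{a_1,a_2,a_3\}$ be given by Proposition \ref{prop:gadget} for the parameter $k+1$. Put $R=\cB(2)\setminus\{\Delta_0\}$, $b=|R|$ and $v=|\cB(0)|$. Let $\xi$ be given by Lemma \ref{lem:test} with $r=\lceil4/\eps\rceil$. Let $\theta>0$ be a small constant, to be fixed in terms of $\cB$ and $k$.

For each injection $\psi\colon\cB(0)\to[n]$, let $P_\psi$ be an independent Poisson variable with mean
\[
\theta p'n^3\cdot\frac{\xi(\psi(a_1),\psi(a_2),\psi(a_3))}{(n-3)(n-4)\cdots(n-v+1)}.
\]
We sample $P_\psi$ copies of the cluster $\psi(R)$. This is a process of the kind considered in Section \ref{sec:hiding}. Let $\cZ$ and $\lambda$ be as defined there.

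\begin{claim}\label{clm:intensity}
There is $C=C(\cB,k)$ such that, for large $n$, every set $S$ of $f$ triangles with $1\le f\le k$ satisfies $\lambda[S]\le C\theta\,(p')^f(np')^{1-f}$.
\end{claim}

\begin{proof}
If $S\subseteq\psi(R)$, then $S=\psi(S')$ for a set $S'\subseteq R$ of $f$ triangles. Given $S$, there are boundedly many possibilities for $S'$ and for the restriction of $\psi$ to the vertices of $S'$. Fix one, and suppose that $S'$ spans $s$ vertices of $\Delta_0$ and $t$ other vertices. By clause (1) of Lemma \ref{lem:test}, the sum of $\Ex[P_\psi]$ over all $\psi$ with this restriction is
\[
O\big(\theta p'n^3\cdot n^{-\min(s,2)-t}\big).
\]
If $s\le2$, then $s+t\ge f+2$ by clause (1) of Proposition \ref{prop:gadget}. If $s=3$, the same clause applied to $S'\cup\{\Delta_0\}$ gives $t\ge f$. In both cases $\min(s,2)+t\ge f+2$. Hence $\lambda[S]=O(\theta p'n^{1-f})$, as claimed.
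\end{proof}

Fix $\theta=\theta_0(b,k)/C$. Since $np'\ge n^\eps$, the hypothesis \eqref{eq:hyp} holds with $p'$ in place of $p$.

\begin{claim}\label{clm:forced}
A.a.s., every cochain $\alpha$ on the complete graph, of any degree, satisfies
\[
\Ex_\xi[T_\alpha]\le\frac{192}{\theta p'n^3}\cdot\df_\alpha(\cZ).
\]
\end{claim}

\begin{proof}
Let $\tau$ be a triple of distinct vertices in the support of $\xi$. The sum of $P_\psi$ over all $\psi$ sending $(a_1,a_2,a_3)$ to $\tau$ is Poisson with mean $\theta p'n^3\xi(\tau)$. By clause (2) of Lemma \ref{lem:test}, this mean is $\Omega(n^{\eps/2})$. So a.a.s.\ all these sums are at least half of their means.

The number of sampled clusters containing a given triangle is Poisson with mean at most $p'\le n^{-1/2}$. It exceeds $6$ with probability at most $n^{-7/2}$, so a.a.s.\ no triangle lies in more than $6$ of them.

Assume both events hold, noting that neither involves $\alpha$. Recall that $T_\alpha$ vanishes on triples with a repeated vertex. Applying clause (2) of Proposition \ref{prop:gadget} to the pullback of $\alpha$ under each $\psi$, we get
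\[
\frac{\theta p'n^3}2\Ex_\xi[T_\alpha]\le\sum_\psi P_\psi\,T_\alpha(\psi(\Delta_0))\le16\sum_\psi P_\psi\df_\alpha(\psi(R))\le96\df_\alpha(\cZ).\qedhere
\]
\end{proof}

\subsection{Proving Theorem \ref{thm:general}}
By Proposition \ref{prop:hiding}, there is a $k$-wise $Y(n,p')$ complex $\cW$ which a.a.s.\ contains $\cZ$. Let $\cY=\cY_0\cup\cW$. On any $k$ triangles, $\cY_0$ and $\cW$ are independent and have product laws with densities $p_0$ and $p'$. So $\cY$ is a $k$-wise $Y(n,p)$. Hence a.a.s.\ $\cZ\subseteq\cY(2)$, and the conclusions of Lemma \ref{lem:structure} and Claim \ref{clm:forced} hold. Assume that they do.

Let $\alpha$ be any cochain of $\cY$, and let $\beta$ be given by clause (3) of Lemma \ref{lem:test}. Since $\mu_1(e)\le4/\binom n2$ and $\df_\alpha(\cZ)\le|\cY(2)|\cdot\|\delta\alpha\|\le pn^3\|\delta\alpha\|$, we have
\[
d(\alpha,\delta\beta)\le8\Ex_{x,y\in[n]}[d(\alpha(xy),\delta\beta(xy))]\le136r^2\Ex_\xi[T_\alpha]\le\frac{136\cdot192\,r^2}{\theta}\cdot\frac p{p'}\cdot\|\delta\alpha\|.
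\]
Thus $h_1^B(\cY,\Sym)\ge c\,p'/p$, where $c=\theta/(136\cdot192\,r^2)$ depends only on $\eps$ and $k$.

By Lemma \ref{lem:structure}, $\pi_1(\cY)$ is non-trivial and hyperbolic. By Lemma \ref{lem:sofic}, it has no non-trivial homomorphism to a sofic group. In particular it is not finite. \qed

\subsection{Proving Theorem \ref{thm:main}}
Apply Theorem \ref{thm:general} with $\eps=\frac12\min(\eta,\frac12-\eta)$ and $p'=p/2$. This gives everything except property (T). Here $p_0\ge p/2=\omega(\log n/n)$, and in this range $\pi_1(Y(n,p_0))$ a.a.s.\ has property (T), by \cite{HKP}. The complexes $\cY_0\subseteq\cY$ have the same $1$-skeleton. So $\pi_1(\cY)$ is a quotient of $\pi_1(\cY_0)$, and has property (T) as well. \qed

\end{document}
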